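\documentclass[11pt]{article}

\usepackage{fullpage,latexsym,amsmath,amsfonts}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\capat}{\mathrm{cap}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{{\it Proof:\/}}{$\Box$\vskip 0.1in}

\begin{document}

\title{A Polynomial Time Approximation Scheme for Total Flow Time\\
       on a Fixed Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n$ jobs with release times, to be scheduled on $m$ unrelated
machines with minimum total flow time. A job can be preempted, but it has to
stay on one machine. We give a deterministic polynomial time approximation
scheme for every fixed $m$. Earlier approximation schemes need
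quasi-polynomial time, and in polynomial time no constant ratio was known,
even for two identical machines.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

We are given $n$ jobs and $m$ machines. Job $j$ is released at time $r_j$ and
needs time $p_{ij}>0$, possibly infinite, on machine $i$. Each job must be
assigned to one machine, on which it may be interrupted and resumed at no
cost. The goal is to minimize the total flow time $\sum_j (C_j-r_j)$, where
$C_j$ is the completion time of $j$. This is the problem
$Rm|r_j,\mbox{pmtn}|\sum F_j$ without migration.

On one machine the rule SRPT (shortest remaining processing time first) is
optimal \cite{Schrage}. For more machines, the approximability of flow time
belongs to the last of the ten open problems of Schuurman and Woeginger
\cite{SW}. Let $P$ be the ratio of the largest to the smallest finite
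processing time. Awerbuch, Azar, Leonardi and Regev \cite{AALR} achieved a
logarithmic ratio on identical machines, and Bansal and Kulkarni \cite{BK}
achieved $O(\log n\log P)$ on unrelated machines; see also \cite{BRS}. When
$m$ is part of the input, no constant ratio is possible unless $\rm P=NP$
\cite{GK,GKM}.

The case of fixed $m$ is different. Bansal \cite{Bansal} showed in 2005 that
it has a quasi-polynomial time approximation scheme (QPTAS). Armbruster,
Rohwedder and Wiese \cite{ARW} gave a QPTAS for unrelated machines that also
allows weights, if the numbers in the input are not too large. These results
left open whether there is a polynomial time approximation scheme (PTAS). To
our knowledge, the best ratio achieved in polynomial time was logarithmic, even
for two identical machines. We show that a PTAS exists.
Table~\ref{tab: results} lists these results.

\begin{table}[htb]
\begin{center}
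\begin{tabular}{l|l}
Machines & Result \\ \hline
one & optimal schedule by SRPT \cite{Schrage} \\
identical, $m$ in the input & ratio $O(\log\min\{n,P\})$ \cite{AALR},
                              no constant ratio \cite{GK,GKM} \\
unrelated, $m$ in the input & ratio $O(\log n\log P)$ \cite{BK} \\
identical or unrelated, $m$ fixed & QPTAS \cite{Bansal,ARW} \\
unrelated, $m$ fixed & PTAS [this paper]
\end{tabular}
\end{center}
\caption{Total flow time with preemption and without migration.}
\label{tab: results}
\end{table}

Our algorithm is a dynamic program over dyadic time intervals. As in earlier
work on flow time \cite{BGK,ARW}, every job gets a deadline from a geometric
grid, so that only $O(\log n)$ deadlines matter at any time. Recording the
amount of work for each of them takes $\Theta(\log^2 n)$ bits, and we can
afford only $O(\log n)$. We close this gap in two steps.

First, we record the amounts with unequal precision. Rounding errors make some
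jobs late, and we can pay for more late jobs at times that are close to the
release of a job with a long flow time. The precision can therefore drop
geometrically as we go from the farthest deadline to the nearest one
(Sections~\ref{sec: structure} and~\ref{sec: plan}).

This is not enough, because the amounts are added along a tree of depth
$\log n$. If the sums are rounded at every level, as in the approximate
addition trees of Lampis \cite{Lampis}, then each of them needs
$\Omega(\log\log n)$ bits. The second step is to keep only $O(\sqrt{\log n})$
such sums and to estimate the others by random counters, with a constant
number of bits per counter on average. The coins for a job are tossed after its
machine is chosen, so the dynamic program cannot select the errors that suit
it. The main point is that nothing is lost from one level of the tree to the
next (Sections~\ref{sec: counters} and~\ref{sec: dp}).

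Besides the ideas already cited, we use random shifting \cite{Arora},
geometric grouping \cite{KK}, probabilistic counting \cite{Morris} and
pessimistic estimators \cite{Raghavan}. Replacing steady progress by random
jumps is also the idea behind Markov chain approximations in control theory
\cite{KD}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structural Properties}
\label{sec: structure}

\paragraph{Basic definitions.}
Fix an integer $K\ge 32$ and let $\eps=1/K$. We will obtain the ratio
$1+O(\eps)$. The constant in $O(\eps)$ is always absolute; all other hidden
constants may depend on $K$ and $m$. Logarithms have base $2$.

We assume that the release times are distinct positive integers, that the
finite processing times are integers not exceeding $2^{L-1}$, and that an
optimal schedule ends by time $2^{L-1}$, where $L=O(\log n)$. The appendix
justifies this. Let $g=\ceil{\sqrt L}$. Increasing $L$ if necessary, we have
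$4KL(L+1)\le 2^g$. The algorithm tries every way of shifting all release times
by an integer in $[0,2^{L-1})$, and keeps the best result.

Job $j$ is \emph{alive} at time $t$ if $r_j\le t<C_j$. The total flow time is
the sum, over integers $t$, of the number of jobs alive at $t$. Once $j$ is
assigned to a machine, $p_j$ is its processing time there. The \emph{cost} of
an assignment is the total flow time when each machine runs SRPT, with ties
broken by index.

We use the following property of SRPT \cite{Schrage}: on one machine, at every
time $t$, no schedule has fewer alive jobs. It allows us to repair a schedule
separately for each $t$.

\begin{lemma}\label{lem: cover}
Consider any schedule of the jobs on one machine, a time $t$, and a set $A$ of
jobs. For $j\notin A$ with $r_j\le t$, let $f_j$ be the fraction of $j$ that is
not processed by time $t$. Then for every integer $\gamma\ge1$, SRPT has at
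most $|A|+\gamma+2^{L/\gamma}\sum_j f_j$ jobs alive at $t$.
\end{lemma}

\begin{proof}
Consider only the jobs outside $A$ with $r_j\le t$. Divide them into $\gamma$
classes, so that processing times within a class differ by a factor of at most
$R=2^{L/\gamma}$. Scan each class by decreasing release time. Select a job if,
without it, the selected jobs of the class have total length less than the sum
of $f_jp_j$ over the jobs scanned so far, this one included. Since $f_j\le1$,
after each step the selected length is at least this sum. Looking at the last
selection, we see that a class has at most $1+R\sum f_j$ selected jobs, where
the sum is over the class.

For every $s\le t$, the unselected jobs with $r_j\ge s$ have total length at
most $\sum_{r_j\ge s}(1-f_j)p_j\le t-s$. Hence some schedule completes all
unselected jobs by time $t$.
\end{proof}

\paragraph{Nodes and profiles.}
A \emph{node} of level $l$ is an interval $W=[s_W,e_W)\subseteq[0,2^L)$ of
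length $2^l$ with $s_W$ divisible by $2^l$. The nodes form a binary tree whose
leaves have length $1$. The \emph{jobs of $W$} are those with
$s_W<r_j\le e_W$, so a leaf has at most one job. The deadlines that we allow at
time $e$ are
\[
D(e)=\{\,d\le 2^L:\ 2^a \mbox{ divides } d \mbox{ and } 0<d-e\le 4K2^a,
      \mbox{ for some integer } a\ge0\,\}.
\]
This set has at most $4K(L+1)$ elements, and at most $4K+1$ of them lie in any
interval $(e+x,e+2x]$. If $e\le e'$, then every element of $D(e)$ after $e'$
belongs to $D(e')$.

A \emph{profile} $X$ puts nonnegative integer masses on integer times. We think
of the mass at $d$ as work that is due at $d$. We write $X(d)$ for the total
mass at times up to $d$, and $|X|$ for the total mass. Thus $\min(X,c)$ consists
of the $c$ most urgent units of $X$, and $(X-c)^+$ is the rest. The profile
$\capat_e(X)$ is obtained by moving all mass after $e$ to $e$.

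\paragraph{Tests.}
A test lets a set of jobs use early deadlines that are not recorded in the
profiles of small nodes. Formally, a \emph{test} $\theta$ consists of a machine,
an internal node $U$ called its \emph{owner}, a bound $N$, deadlines
$t_1\le\dots\le t_{\kappa+1}$ in $D(e_U)$ with
$t_{\kappa+1}-e_U\le 2^{2g}(t_1-e_U)$, and, for $k=1,\dots,\kappa$, a size
$z_k>0$ and an integer capacity $V_k$.

Each job $j$ chooses a machine and one of the following \emph{options}. The
option determines a profile and a \emph{quoted deadline} $\bar d_j$.
\begin{description}
\item{(o1)} The job is \emph{plain} with some deadline $d$. Its profile has mass
$p_j$ at $d$, and $\bar d_j=d$.
\item{(o2)} The job joins \emph{group} $k\le\kappa$ of a test on its machine,
where $j$ must be a job of the owner $U$. It chooses an integer $x_j$ with
$z_k\le x_j\le p_j$. Its profile has a \emph{first part} $p_j-x_j$ at $e_U$ and a
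\emph{second part} $x_j$ at $t_{\kappa+1}$, and $\bar d_j=t_k$.
\end{description}
Let $Y_k$ be the sum of $x_j$ over the groups $1,\dots,k$ of a test. Index $k$
\emph{passes} if $Y_k\le V_k$, and otherwise it \emph{fails}. Index $\kappa+1$
always passes. The \emph{effective deadline} $\delta_j$ of a job in group $k$ is
$t_l$, where $l\ge k$ is the first index that passes. For a plain job,
$\delta_j=\bar d_j$. The \emph{damage} of a test is the sum of
$\delta_j-\bar d_j$ over its jobs.

\paragraph{Plans.}
A \emph{plan} consists of a set of tests, an option for each job, and, for each
machine and node $W$, an \emph{input} profile $I_W$ and an \emph{output} profile
$O_W$. The input is the work of earlier jobs that will be done in $W$. The
output is the work of the jobs of $W$ that is left at $e_W$; it must be supported
on $D(e_W)$. No test may have more than $N$ jobs. Let $T_W$ be the latest
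deadline quoted by a job of $W$ on the given machine, or $0$ if there is none.
On each machine we require the following.
\begin{description}
\item{(p1)} At the root, both profiles are zero. At a leaf, $|I_W|\le1$, and
$O_W$ is the profile of its job (zero if it has no job on this machine).
\item{(p2)} Let $W=[s,e)$ have children $W_1=[s,b)$ and $W_2=[b,e)$. There are
integers $a$ and $c$ with $I_W(b)\le a\le|I_W|$ and
$O_{W_1}(e)\le c\le|O_{W_1}|$ such that
\[
I_{W_1}=\capat_b(\min(I_W,a)),\qquad
I_{W_2}=(I_W-a)^+ +\capat_e(\min(O_{W_1},c)).
\]
The output $O_W$ is obtained from $X=(O_{W_1}-c)^++O_{W_2}$ by the next two
steps.
\item{(p3)} \emph{Reservation.} For each test owned by $W$, in a fixed order,
replace $X(d)$ by
\[
\min\{X(d)+V(d),\,X(t_{\kappa+1})\}\qquad\mbox{for all } d<t_{\kappa+1}.
\]
Here $V(d)$ is the maximum of $0$ and of all $V_k$ with $t_k\le d$.
\item{(p4)} \emph{Rounding.} Let $b_1<b_2<\dots$ be the support of $X$. For
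$h=1,2,\dots$, as long as $b_{h+1}$ exists, let
\[
\gamma_h=\left\lfloor\eps\sqrt{\frac{(T_W-e)^+}{b_{h+1}-e}}\right\rfloor .
\]
If $\gamma_h\ge1$, round the current mass at $b_h$ down to
\[
\mu_h=1+\left\lceil 4g+\frac{L}{\gamma_h}+\log\frac{b_{h+1}-e}{b_h-e}\right\rceil
\]
significant bits, and add the remainder to the mass at $b_{h+1}$.
\end{description}
The \emph{price} of the plan is $\sum_j(\bar d_j-r_j)$.

\begin{theorem}\label{thm: sound}
The cost of the assignment of a plan is at most $1+O(\eps)$ times its price,
plus the total damage of its tests.
\end{theorem}

\begin{proof}
Consider one machine. We first build a schedule by letting the masses stand for
actual, infinitely divisible work of the jobs. The time at which a piece of work
sits in a profile is its \emph{tag}.

In (p2) the work is divided as the formulas say. In (p3), take each job of the
test, and lower to $\delta_j$ all tags of its second part that lie in
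$(\delta_j,t_{\kappa+1}]$. The work that this brings to tags at most $d$ belongs
to groups $1,\dots,l$, where $l$ is the last passing index with $t_l\le d$. Its
amount is at most $Y_l\le V(d)$. We can therefore reach exactly the profile
required by (p3) by lowering some more tags. In (p4) we take the same fraction of
the work of every job at $b_h$. We call this a \emph{move} with \emph{allowance}
$\gamma_h$, and say that it is \emph{active} at times $t$ with
$e_W\le t<b_{h+1}$. Only moves raise tags.

All work ends up in the inputs of the leaves, and we process it there. By (p1)
this is a schedule. It respects release times, and each piece is processed by the
last tag that it had in an output.

Suppose that a piece of job $j$ is not processed by time $t\ge\delta_j$. We claim
that it was carried by a move that is active at $t$. If its tag was ever at most
$t$, take the move that raised it above $t$. Otherwise the piece belongs to the
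second part of a job in a test, and $e_U<\delta_j\le t<t_{\kappa+1}$. It was
still in the output when the test was applied, and its tag was not lowered to
$\delta_j$. So a move at a node inside $U$ had raised its tag above
$t_{\kappa+1}$, and that move is active at $t$.

Let $\gamma(t)$ be the largest allowance of a move active at $t$, or $0$ if there
is none. For a move $M$, let $\phi_M$ be the sum over jobs of the fraction of the
job that it carries, and let $\gamma_M$ be its allowance. Apply
Lemma~\ref{lem: cover} with $\gamma(t)$ and $A=\{j:r_j\le t<\delta_j\}$. (If
$\gamma(t)=0$, then only jobs of $A$ are unfinished.) Summing over $t$, the cost
is at most
\begin{equation}\label{eqn: three terms}
\sum_j(\delta_j-r_j)\;+\;\sum_t\gamma(t)\;+\;
\sum_M 2^{L/\gamma_M}\phi_M\,(b_{h+1}-e_W),
\end{equation}
where $h$ and $W$ are those of $M$. The first term is the price plus the damage.

For the second term, write $F_j=\bar d_j-r_j$. For a move at $W$ that is active
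at $t$, choose a job $j$ of $W$ with $\bar d_j=T_W$. Then $t<\bar d_j$, and the
allowance is at most $\eps\sqrt{F_j/(t+1-e_W)}$. The right ends of the nodes of
$j$ cut $[r_j,\bar d_j)$ into intervals whose lengths, except for the last one,
are distinct powers of two. On an interval of length $x$, the bounds that refer
to $j$ add up to at most $2\eps\sqrt{F_jx}$. Hence
$\sum_t\gamma(t)\le9\eps\sum_jF_j$.

For the third term, let $\Pi_j$ be the integral of $(\mbox{tag}-r_j)/p_j$ over
the work of $j$ that is currently in an output. Initially
$\Pi_j\le2^{2g}F_j$. A move carries at most a fraction
\[
2^{1-\mu_h}\le 2^{-4g}\,2^{-L/\gamma_h}\,\frac{b_h-e_W}{b_{h+1}-e_W}
\]
of the work at $b_h$. So it raises each $\Pi_j$ by at most $2^{-4g}\Pi_j$, and it
contributes at most $2^{-4g}\sum_j\Pi_j$ to (\ref{eqn: three terms}), with $j$
ranging over the jobs of $W$. The nodes of one job have at most
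$4KL(L+1)\le2^g$ moves in total. Therefore $\Pi_j\le2^{2g+1}F_j$ throughout, and
the third term is at most $2^{1-g}\sum_jF_j\le\eps\sum_jF_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Short Plan of Small Price}
\label{sec: plan}

From now on $C$ is a sufficiently large constant that depends on $K$. A profile
is \emph{short at $e$} if it is supported on at most $Cg$ points of $D(e)$, and
its masses are at most $2^L$ and have at most $CL$ significant bits in total.
There are $2^{O(L)}$ such profiles. A test is \emph{open} at $W$ if its owner
contains $W$ and some job of $W$ joins it. A plan is \emph{short} if, for every
machine and node $W$, the input is short at $s_W$, the output is short at $e_W$,
and at most $Cg$ tests are open at $W$.

Fix an optimal assignment, scheduled by SRPT. In this section $C_j$ refers to
this schedule, and $\OPT$ is its cost. We turn it into a short plan, the
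\emph{reference plan}. We will use the fact that jobs alive on one machine at
time $e$ complete in the order of their remaining lengths at $e$, and that none
of them is processed after $e$ before the earlier ones are complete.

\paragraph{Deadlines.}
For a job $j$ and $l\ge0$, let $e_l=2^l\ceil{r_j/2^l}$ and $c_l=e_l+K2^l$. Thus
$e_l$ is the right end of the level-$l$ node of $j$. The \emph{grid} of $j$
consists of the integers in $(r_j,c_0]$ and, for each $l$, the multiples of $2^l$
in $(c_l,c_{l+1}]$. It contains every $c_l$ and every $e_l>r_j$. Its part after
$c_l$ is the same for all jobs of the same level-$l$ node. For every $e\ge r_j$,
its points in $(e,2^L]$ belong to $D(e)$.

Let $l$ be the largest level with $e_l<C_j$, and let
\[
C'_j=\max\{C_j,\ e_l+\floor{2^l/(KL)}\}.
\]
Define $d_j$ as the first grid point that is at least $C'_j$. Since
$e_{l+1}=e_l+2^l$ is a grid point, $d_j\le e_{l+1}$.

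\begin{lemma}\label{lem: deadlines}
{\rm (a)} For some shift, $\sum_j(d_j-r_j)\le(1+\eps)^2\,\OPT$.

\noindent{\rm (b)} If $j$ is a job of $W$ and $d_j>e_W$, then $C_j>e_W$ and
$d_j-e_W\ge|W|/(2KL)$.

\noindent{\rm (c)} Among the jobs of a level-$l$ node that have $d_j>c_l$, the
deadline $d_j$ is a nondecreasing function of $C_j$.
\end{lemma}

\begin{proof}
(a) For a uniformly random shift and $l<L$, the probability of $e_l<C_j$ is at
most $(C_j-r_j)/2^l$. Summing over $l$ gives $\E[C'_j-C_j]\le\eps(C_j-r_j)$. By
the spacing of the grid, $d_j-C'_j\le\eps(C'_j-r_j)$.

(b) Let $l$ be as in the definition of $C'_j$. As $e_W<d_j\le e_{l+1}$, the level
of $W$ is at most $l$. So $e_W\le e_l<C_j$, and
$d_j-e_W\ge\max\{1,\floor{2^l/(KL)}\}$.

(c) These jobs share all $e_{l'}$ with $l'\ge l$, and by (b) they complete after
$e_l$. So $C'_j$ is the same nondecreasing function of $C_j$ for all of them.
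They also share the grid after $c_l$.
\end{proof}

We fix a shift as in (a).

\paragraph{Cells.}
Let $\ell_j$ be the largest multiple of $g$ with $c_{\ell_j}<d_j$, or $0$ if
there is none. The \emph{owner} of $j$ is its node $U$ of level $\ell_j$. If $U$
is not a leaf, then
\begin{equation}\label{eqn: range}
K|U|\;<\;d_j-e_U\;\le\;(K+1)2^g|U|.
\end{equation}
The upper bound holds for leaves too. Let $x_j\ge 1$ be the remaining length of
$j$ at time $e_U$. A \emph{cell} is a maximal set of jobs with the same machine,
the same owner, and the same \emph{size class} $\floor{(\log x_j)/g}$. Within a
cell, both $x_j$ and $d_j$ are nondecreasing in the order of completion. A cell
is \emph{open} at $W$ if its owner contains $W$ and it includes a job of $W$.

\begin{lemma}\label{lem: cells}
On each machine, at most $3(L/g+1)$ cells are open at any node $W$.
\end{lemma}

\begin{proof}
We may assume that $W$ is not a leaf. List the jobs of $W$ in open cells in the
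order of completion. They are all alive at $e_W$, and their remaining lengths at
$e_W$ are nondecreasing. By Lemma~\ref{lem: deadlines}(c), $\ell_j$ is
nondecreasing too. For each of the at most $L/g+1$ possible owners $U$, at most
one listed job is processed during $[e_W,e_U)$ and is still alive at $e_U$.
Delete these jobs from the list. For the others, $x_j$ is the remaining length at
$e_W$. So the owner and the size class are both monotone along the list, and each
takes at most $L/g+1$ values.
\end{proof}

\paragraph{Options.}
Consider a cell with owner $U$ and $n'$ jobs. The \emph{rank} of a job is its
position in the reverse order of completion, so the last job has rank $1$. Each
job of rank at most $K$ is plain with deadline $d_j$. If $n'>K$, call the other
jobs \emph{deferred}, and let $d^*$ be the deadline $d_j$ of the job of rank $K$.

Put $q_0=n'$ and $q_k=q_{k-1}-\floor{q_{k-1}/K}$, and let $\kappa+1$ be the first
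index with $q_{\kappa+1}\le\max\{K,\eps n'2^{-g}\}$. Then $\kappa=O(g)$, and
$q_k\ge\max\{K,(1-\eps)q_{k-1}\}$ for $k\le\kappa+1$. For $k=1,\dots,\kappa+1$,
let $G_k$ be the set of jobs with ranks in $(q_k,q_{k-1}]$. Let $v_k$ be the sum
of $x_j$ over $G_k$, and let $z_k$ be the largest power of two that is at most
every $x_j$ in $G_k$. Since $|G_k|/4\le|G_{k+1}|\le|G_k|$, we have
\begin{equation}\label{eqn: volumes}
v_{k+1}\ge v_k/4,\qquad v_k\le2^gv_1,\qquad v_k\le2|G_k|z_{k+1}
\qquad(1\le k\le\kappa).
\end{equation}

The deferred jobs of rank at most $q_\kappa$ are plain with deadline $d^*$. If
$\kappa\ge1$, the cell has a test with owner $U$. Its groups are
$G_1,\dots,G_\kappa$, with the numbers $x_j$ and $z_k$ defined above. For
$k\le\kappa$, let $t_k$ be the deadline $d_j$ of the last job of $G_{k+1}$, and
let $t_{\kappa+1}=d^*$. The bound $N$ is the power of two in $[2n',4n')$. The
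capacities are chosen in the next section. Here we need only that
\begin{equation}\label{eqn: capacity}
V_k\le v_1+\dots+v_{k+1}.
\end{equation}

\begin{theorem}\label{thm: plan}
If {\rm(\ref{eqn: capacity})} holds, these options extend to a short plan of
price at most $(1+O(\eps))\OPT$.
\end{theorem}

\begin{proof}
\emph{Price.} Consider a cell with $n'>K$. A job of rank $\rho$ that joins the
test quotes the deadline of a job of rank at least $(1-\eps)^2\rho$. If
$\eps n'2^{-g}\le K$, the same holds for all jobs of the cell. For any $t$, such
a change multiplies the number of deadlines after $t$ by at most $(1-\eps)^{-2}$.
So it multiplies $\sum(d_j-e_U)$ by at most this factor. If $\eps n'2^{-g}>K$,
there are also at most $2\eps n'2^{-g}$ plain deferred jobs. By
(\ref{eqn: range}) they add at most $4\eps\sum(d_j-e_U)$, where the sum is over
the cell. Now apply Lemma~\ref{lem: deadlines}(a).

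\emph{Profiles.} Fix a machine. In (p2), let $a$ be the time that the optimal
schedule gives in $W_1$ to jobs with $r_j\le s$. Let $c$ be the time that it
gives in $W_2$ to the jobs of $W_1$.

We claim that $|O_W|$ is the total remaining length of the jobs of $W$ at $e_W$,
and that $O_W(d)$ is at most the work done on these jobs during $[e_W,d)$. In
this bound we omit, for $d<d^*$, the work done after $e_U$ on deferred jobs whose
owner $U$ strictly contains $W$. The claim holds at the leaves. At an internal
node, it shows that $c$ is in the required range, and it passes from the children
to $X$, with the omissions of the children. A reservation adds at most $V_k$ to
$X(d)$, for some $k$ with $t_k\le d<d^*$. By (\ref{eqn: capacity}) this is covered
by the omitted work of its cell, because $G_1,\dots,G_{k+1}$ are complete by time
$t_k$. Rounding only decreases $X(d)$. This proves the claim.

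By induction from the root, $|I_W|$ is the time given in $W$ to jobs with
$r_j\le s_W$, and $I_W(d)$ is at most the part of this time before $d$. So $a$ is
in the required range, and (p1) holds.

\emph{The outputs are short.} Just before the rounding at $W$, every point in the
support of $X$ lies on the grid of some job of $W$, and hence in $D(e_W)$. The
points are of two kinds.

A point of the first kind is the deadline $d_j$ of a job whose owner is contained
in $W$. By Lemma~\ref{lem: deadlines}(b) and (\ref{eqn: range}), its distance
from $e_W$ is between $|W|/(2KL)$ and $(K+1)2^g|W|$. There are $O(g)$ such
points. A point of the second kind comes from an open cell whose owner $U$
strictly contains $W$. It is either $e_U$ or the deadline of one of the last $K$
jobs of the cell. By Lemma~\ref{lem: cells} there are $O(g)$ of these as well.

At most one point lies after $T_W$. Indeed, every job quotes at least $d_j$, so
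such a point must be the deadline $d^*$ of a cell of the second kind. Order these
cells by the level of the owner, and then by size class. All deadlines in an
earlier cell are at most those in a later cell. So $d^*\le T_W$ for all these
cells but the last.

It follows that only $O(1)$ points have a distance of more than
$\eps^2(T_W-e_W)$ from $e_W$. Hence only $O(1)$ masses are left unrounded. Each
time the distance is halved, the bound under the floor in $\gamma_h$ grows by a
factor of $\sqrt2$, and we pass at most $4K+1$ points. Thus the terms
$L/\gamma_h$ add up to $O(L)$. The logarithms in $\mu_h$ telescope to at most
$L$. Therefore $\sum_h\mu_h=O(g^2+L)=O(L)$.

\emph{The inputs are short.} By induction, $I_W$ is supported on $D(s_W)$. The
input of a right child $W_2$ agrees with $O_{W_1}$ on $W_2$, except at the right
end and at the at most $4K+1$ points of $D(s)\cap(b,e]$. The input of a left child
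agrees with that of its parent, except at its own right end. So every input is a
restriction of an output, changed at $O(1)$ points.

The bound on open tests follows from Lemma~\ref{lem: cells}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counters}
\label{sec: counters}

The dynamic program cannot store the sums $Y_k$, so it cannot compute the damage
of a test. In this section we bound the damage by a function of $\kappa$ other
sums, for which a low precision is enough. The difficulty is that $Y_k$ may have
to be known up to an error far smaller than the volumes of the earlier groups. We
therefore reach some of the $Y_k$ by subtraction from later ones.

\paragraph{Monitored tests.}
A \emph{monitored test} is a test with the following data for $k=1,\dots,\kappa$:
powers of two $\tau_k$ and $\zeta_k$ (with integer exponents of either sign),
integers $A_k\ge1$ and $\alpha_k\ge2$, and a side, left or right. Put
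$\zeta_0=0$. The \emph{parent} $\pi(k)$ is the nearest index on the given side of
$k$, within $\{0,\dots,\kappa\}$, that has a smaller $\zeta$. It is required to
exist. Define $\hat Y_0=Y_0=0$ and
\[
\hat Y_k=\hat Y_{\pi(k)}\pm\alpha_k\zeta_k,
\]
with the plus sign when $\pi(k)<k$. The capacities are
$V_k=\floor{\hat Y_k+\tau_k}$.

\emph{Counter} $k$ covers the groups whose volumes add up to $|Y_k-Y_{\pi(k)}|$.
Its \emph{unit} is $u_k=\zeta_k/\alpha_k$, its \emph{value} is
$y_k=|Y_k-Y_{\pi(k)}|/u_k$, and its \emph{target} is $\lambda_k=\alpha_k^2$.
Write $f\succeq k$ if $f\ge1$ is $k$ or an ancestor of $k$. With
$\sigma_k=\tau_k/A_k$, define
\begin{equation}\label{eqn: xi}
\xi_k=\frac{Y_k-\hat Y_k}{\sigma_k}
     =\sum_{f\succeq k}\pm\frac{\zeta_f}{\alpha_f\sigma_k}\,(y_f-\lambda_f).
\end{equation}
Put $\sigma_0=\xi_0=0$ and
$\nu_k=(|\hat Y_k-\hat Y_{k-1}|+\sigma_k+\sigma_{k-1})/z_k$.

\begin{lemma}\label{lem: majorant}
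Whichever jobs join a monitored test, its damage is at most
\begin{equation}\label{eqn: majorant}
\sum_{1\le k\le l\le\kappa}\nu_k\,(t_{l+1}-e_U)\,\bigl(1+\exp(-\xi_{k-1})\bigr)
\exp\Bigl(\xi_k+\sum_{c=k}^{l}(\xi_c-A_c)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the jobs of group $k$ have effective deadline $t_{l+1}$, where
$l\ge k$. Then the indices $c=k,\dots,l$ all fail. Since $Y_c$ is an integer, this
means that $\xi_c>A_c$. Each job of the group adds at most $t_{l+1}-e_U$ to the
damage. The number of these jobs is at most
\[
\frac{Y_k-Y_{k-1}}{z_k}
=\frac{\hat Y_k-\hat Y_{k-1}+\sigma_k\xi_k-\sigma_{k-1}\xi_{k-1}}{z_k}
\le\nu_k\exp(\xi_k)\bigl(1+\exp(-\xi_{k-1})\bigr).
\]
So the summand for $(k,l)$ covers the damage of group $k$.
\end{proof}

Expand each summand of (\ref{eqn: majorant}) into two \emph{terms}. By
(\ref{eqn: xi}), each term has the form
\[
w\,\exp\bigl(\tfrac13\langle\omega,y-\lambda\rangle\bigr),
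\]
where the number $w>0$ and the vector $\omega$ depend only on the data of the
test.

We encode a monitored test, apart from its machine and owner, as follows. The
numbers $N$ and $z_k$ must be powers of two. For each of the sequences
$\log z_k$, $\log\tau_k$, $\log\zeta_k$, and for the sequence of positions of the
$t_k$ in $D(e_U)$, we write the first entry in binary and the differences in
unary. We write $\kappa$ and the $A_k$ in unary, $\log N$ and the $\alpha_k$ in
binary, and one bit for each side. The test is \emph{valid} if this takes at most
$Cg$ bits, if $\log N$ and the first entries are at most $CL$ in absolute value,
and if $|\omega_f|\le\frac14$ for all terms and all $f$.

\begin{lemma}\label{lem: monitors}
Each test of the reference plan can be made a valid monitored test that satisfies
{\rm(\ref{eqn: capacity})}. Moreover, for the jobs that join it in the reference
plan, we have $y_f\le\lambda_f$ for all $f$, and
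\begin{equation}\label{eqn: small terms}
\sum_{(w,\omega)}w\,
\exp\Bigl(\sum_f\bigl(|\omega_f|\,(\lambda_f-y_f)+4\omega_f^2\lambda_f\bigr)\Bigr)
\;\le\;O(\eps)\sum_{k=1}^{\kappa}|G_k|\,(t_k-e_U).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_k$ be the largest power of two not exceeding $v_k/8$, and let
\[
A_k=K+\log\frac{z_{k+1}}{z_k}+
    \Bigl\lceil\log\frac{t_{k+1}-e_U}{t_k-e_U}\Bigr\rceil .
\]
The sizes in a cell differ by a factor of at most $2^g$. Together with
(\ref{eqn: range}), this gives $\sum_kA_k=O(g)$.

\emph{Choice of the parents.} Place the indices $0,\dots,\kappa$ on a line, with
index $k$ at position $Y_k$. We remove all indices except $0$ in rounds, one round
for each power $\zeta$ of $8$, in decreasing order. In round $\zeta$, a remaining
index $k\ge1$ is \emph{ready} if $64\zeta\le\sigma_k$. Remove the first, third,
fifth, \dots\ ready index from the left. No two of these are neighbors among the
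remaining indices. For each removed index $k$, set $\zeta_k=\zeta$, let $\pi(k)$
be its closer remaining neighbor, and let
$\alpha_k=\ceil{|Y_k-Y_{\pi(k)}|/\zeta_k}$. This parent agrees with the definition
above. By (\ref{eqn: volumes}), $|Y_k-Y_{\pi(k)}|\ge v_k/4$, so $\alpha_k\ge2$.
Also $0\le\lambda_k-y_k\le\alpha_k$.

\emph{Length of the encoding.} Every round removes at least half of the ready
indices. So the indices spend at most $\kappa$ rounds in total being ready without
being removed, and $\sum_k\log(\sigma_k/\zeta_k)=O(\kappa)$. Consequently
$\sum_k\log(v_k/\zeta_k)=O(g)$.

Now consider the product of the gaps between consecutive remaining indices. It
starts at $\prod_kv_k$ and ends at $1$. Removing $k$ either deletes the last gap,
or replaces two gaps $x\le x'$ by $x+x'\le2x'$. In both cases it multiplies the
product by at most $2/|Y_k-Y_{\pi(k)}|$. Hence
\[
\prod_k|Y_k-Y_{\pi(k)}|\le2^\kappa\prod_kv_k,
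\]
and so $\sum_k\log\alpha_k=O(g)$.

By (\ref{eqn: volumes}), $\log\tau_k$ drops by at most $2$ in each step, and it
ends at most $g+1$ above its first value. So its total variation is $O(g)$. The
same follows for $\log\zeta_k$. The sequences $z_k$ and $t_k$ are monotone, with
$O(g)$ possible values. Thus the encoding has $O(g)$ bits.

\emph{Capacities.} The number $\zeta$ drops by a factor of at least $8$ from an
index to its parent. Therefore
\begin{equation}\label{eqn: rows}
\sum_{f\succeq k}\zeta_f/\zeta_k\le2\qquad\mbox{for every }k.
\end{equation}
It follows that $|\hat Y_k-Y_k|\le2\zeta_k\le\tau_k$. So
$V_k\le Y_k+2\tau_k\le Y_k+v_{k+1}$, which is (\ref{eqn: capacity}).

\emph{Terms.} An index gets at most two children in each round. So $f$ has at most
$3^i$ descendants $k$ with $\zeta_k=8^i\zeta_f$, and
\begin{equation}\label{eqn: columns}
\sum_{k:\,f\succeq k}\zeta_f/\zeta_k\le\sum_{i\ge0}(3/8)^i\le2
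\qquad\mbox{for every }f.
\end{equation}
The exponent of a term for $(k,l)$ involves $\xi_c$ only for $k-1\le c\le l$, with
coefficients of absolute value at most $2$. By (\ref{eqn: xi}),
\[
|\omega_f|\,\alpha_f\le\frac{6}{64}\sum_c\frac{\zeta_f}{\zeta_c},
\]
where the sum is over those $c\ge 1$ in this range with $f\succeq c$. Now
(\ref{eqn: columns}) gives $|\omega_f|\alpha_f\le\frac14$, so the test is valid.
From (\ref{eqn: rows}) we get $\sum_f|\omega_f|\alpha_f\le(l-k+2)/4$. The exponent
in (\ref{eqn: small terms}) is therefore at most
$2\sum_f|\omega_f|\alpha_f\le l-k+1$.

Finally, by (\ref{eqn: volumes}),
\[
\nu_k\le\frac{v_k+2\tau_k+2\tau_{k-1}}{z_k}\le\frac{3v_k}{z_k}
     \le6|G_k|\,\frac{z_{k+1}}{z_k},
\]
where $\tau_0=0$. By the choice of the $A_c$, both terms for $(k,l)$ have
\[
w=\nu_k(t_{l+1}-e_U)\exp\Bigl(-\sum_{c=k}^lA_c\Bigr)
 \le6|G_k|\,(t_k-e_U)\exp(-K(l-k+1)).
\]
Summing over $l$ proves (\ref{eqn: small terms}).
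\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Dynamic Program for $Rm|r_j,\mbox{\rm pmtn}|\sum F_j$}
\label{sec: dp}

From now on, all tests are valid monitored tests.

\paragraph{States and hints.}
While the algorithm chooses the options of the jobs from left to right, it keeps
for each test a random \emph{state} $S\in\mathbb N^\kappa$, initially $0$. When a
job with second part $x$ joins group $k$, each counter $f$ that covers group $k$
is increased by $x/u_f$, rounded up or down at random so that the mean is
preserved. These roundings are independent. If $\Delta$ is such a rounding of a
number $x'\ge0$, then
\begin{equation}\label{eqn: mgf}
\E\,\beta^{\Delta}\le\exp((\beta-1)x')\qquad\mbox{for all }\beta>0.
\end{equation}
Let $\Gamma=2\kappa+2g$. As soon as $\sum_fS_f/\lambda_f>3\Gamma$, the state is
replaced by the symbol $\bot$, and it stays there.

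A \emph{hint} is either $\bot$ or a vector $H\in\mathbb N^\kappa$ with
$\sum_fH_f/\lambda_f\le\Gamma$. Hints are chosen freely by the dynamic program.
They serve as its guess of what the state ought to be. A test has at most
$\binom{3\Gamma+\kappa}{\kappa}\prod_f\lambda_f+1=2^{O(g)}$ states and hints.

For each term $(w,\omega)$ of the test, define
\begin{eqnarray*}
M_1&=&\prod_f\exp(\omega_fy_f)\,(1-\omega_f)^{S_f},\\
M_2&=&\prod_f(1-\omega_f)^{-S_f}
      \Bigl(\frac{1-2\omega_f}{1-\omega_f}\Bigr)^{H_f},\\
M_3&=&\prod_f\Bigl(\frac{1-\omega_f}{1-2\omega_f}\Bigr)^{H_f}
      \exp(-\omega_f\lambda_f).
\end{eqnarray*}
Here $y$ refers to the jobs that have joined so far. We set $M_1=0$ if $S=\bot$,
and $M_3=0$ if $H=\bot$. When neither is $\bot$, the three numbers multiply to
$\exp\langle\omega,y-\lambda\rangle$.

Let $B=N(t_{\kappa+1}-e_U)$, which is an upper bound on the damage. The
\emph{potential} of the test is
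\begin{equation}\label{eqn: potential}
\Phi(S,H)=\sum_{(w,\omega)}wM_2\;+\;
B\,2^{-\Gamma}\prod_f\Bigl(1+\frac1{\lambda_f}\Bigr)^{S_f}
                     \Bigl(1-\frac1{\lambda_f}\Bigr)^{H_f},
\end{equation}
except that $\Phi(S,H)=B$ if $S$ or $H$ is $\bot$. When all its jobs have joined,
and the state and the hint are $S$ and $H$, the test is \emph{charged}
\[
\Phi(S,H)+\sum_{(w,\omega)}w(1+M_3).
\]
Every job is charged $\bar d_j-r_j$. No charge depends on $y$.

\paragraph{Labels.}
A \emph{label} of a node $W$ gives, for each machine, short profiles $I_W$ and
$O_W$, a number $T_W\le2^L$, and a list of at most $Cg$ tests whose owners contain
$W$. For each listed test it also gives an \emph{entry hint}, an \emph{exit hint},
and a \emph{count}, which is an integer of at most $2^{L+1}$ with at most $g$
significant bits. A node has $2^{O(L+g^2)}=n^{O(1)}$ labels. The listed tests that
$W$ does not own are \emph{inherited}.

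A label of a leaf is \emph{consistent} with an option of its job (or with the
absence of a job) if (p1) holds, the numbers $T_W$ are correct, and the test that
the job joins, if any, is listed with count $1$. All other counts must be $0$.

A label of an internal node $W$ is \emph{consistent} with labels of its children
if the following hold.
\begin{description}
\item{(c1)} On each machine, $T_W=\max\{T_{W_1},T_{W_2}\}$, and (p2)--(p4) hold
with the listed tests that $W$ owns.
\item{(c2)} Every test inherited by a child is listed by $W$.
\item{(c3)} For each test listed by $W$, the count is the sum of the counts of the
children, rounded up to $g$ significant bits. The entry hint of $W$ is that of
$W_1$, the exit hint of $W_1$ is the entry hint of $W_2$, and the exit hint of
$W_2$ is that of $W$. A child that does not list the test has count $0$ and leaves
the hint unchanged.
\item{(c4)} Each listed test owned by $W$ has entry hint $0$ and count at most $N$.
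\end{description}
Consistent labels on the whole tree, with zero profiles at the root, determine a
plan. The reference plan has such labels for any sequence of hints that starts at
$0$ and changes only when a job joins the test: list the open tests, and note that
the counts exceed the true numbers by a factor of at most $(1+2^{1-g})^L\le2$.

\paragraph{The table.}
The table has an entry for each node $W$, each label $\Lambda$, and each tuple $S$
of states of the inherited tests. This makes $n^{O(1)}$ entries. An entry stores a
\emph{choice}, which is a consistent option if $W$ is a leaf, and a consistent
pair of labels of the children otherwise.

The choices define a randomized procedure, the \emph{run} of the entry. At a leaf,
it takes the stored option and updates the state. At an internal node, it starts
the tests owned by $W$ in state $0$. It then runs the entry of $W_1$ given by the
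stored label and the current states, and after that the entry of $W_2$ given by
the stored label and the new states. Finally it charges the tests owned by $W$,
using their exit hints. The \emph{value} of the entry is
\[
\val(W,\Lambda,S)=\E\Bigl[\mbox{charges of the run}
 +\sum_{\theta\ \rm inherited}
  \Phi_\theta(\mbox{final state},\mbox{exit hint})\Bigr].
\]

We fill the table from the leaves up. For each entry we try all choices and keep
one of minimum value. We also store the expected charge and the joint distribution
of the final states, from which the parent can evaluate its own choices. Labels
that have no consistent choice are discarded; this does not depend on $S$. All of
this takes polynomial time. The only irrational numbers involved are values of
$\exp$, and it suffices to compute them to polynomially many bits.

Let $\val^*$ be the smallest value of a root entry with zero profiles. The next two
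lemmas compare it with the cost of the run and with the optimum.

\begin{lemma}\label{lem: run}
In polynomial time we can find, deterministically, a plan whose price plus total
damage is at most $\val^*$.
\end{lemma}

\begin{proof}
Run the best root entry. At any moment of the run, let
\[
\Xi=\E[\mbox{total charge}\mid\mbox{the run so far}]
    +\sum_{\theta\ \rm started}\ \sum_{(w,\omega)}w(M_1-1).
\]
Initially $\Xi=\val^*$, and starting a test does not change it. The option of a job
is chosen before its coins are tossed. By (\ref{eqn: mgf}) with
$\beta=1-\omega_f$, the update does not increase the expectation of any $M_1$. So
every leaf has an outcome that does not increase $\Xi$.

We can find such an outcome. There are at most $2^\kappa$ outcomes, and $\Xi$ can
be evaluated for each of them. Indeed, the rest of the run consists of the pending
calls and charges at the ancestors of the leaf, and we can go up through these
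ancestors using the stored charges and distributions. At each ancestor, the tests
that are not listed by the current child have known states.

At the end, $\Xi$ is the price of the plan plus, for each test,
$\Phi(S,H)+\sum w(M_1+M_3)$. If $S$ or $H$ is $\bot$, this is at least $B$.
Otherwise it is at least
\[
\sum w(M_1+M_2+M_3)\ge\sum w(M_1M_2M_3)^{1/3}
 =\sum w\exp\bigl(\tfrac13\langle\omega,y-\lambda\rangle\bigr).
\]
In both cases it is at least the damage, by Lemma~\ref{lem: majorant}.
\end{proof}

\begin{lemma}\label{lem: value}
For the shift fixed in Section~\ref{sec: plan}, $\val^*\le(1+O(\eps))\OPT$.
\end{lemma}

\begin{proof}
We give the reference plan random hints. For each of its tests, the hint starts at
$0$ and is updated by the same rule as a state, applied to the jobs that join the
test in the reference plan. It uses its own independent coins, and it
\emph{dies}, that is, becomes $\bot$, as soon as $\sum_fH_f/\lambda_f>\Gamma$. Each
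node $W$ thus gets a random label $\Lambda_W$. For a test $\theta$ with final hint
$H$, let
\[
\chi_\theta=\Phi(0,0)+B\Pr[H=\bot]+\sum_{(w,\omega)}w(1+\E M_3).
\]
Let $\chi(W)$ be the sum of $\bar d_j-r_j$ over the jobs of $W$, plus the sum of
$\chi_\theta$ over the tests whose owners are contained in $W$.

We claim that for every node $W$, every fixed tuple $S$ of states, and every fixed
history of the hints before $W$,
\begin{equation}\label{eqn: induction}
\E\,\val(W,\Lambda_W,S)\le\chi(W)+\sum_{\theta\ \rm inherited}
\Bigl(\Phi_\theta(S_\theta,H_\theta)+B_\theta\Pr[\mbox{the hint of $\theta$ dies in }W]\Bigr).
\end{equation}
Here $H_\theta$ is the entry hint, and the expectation is over the coins of the
hints in $W$.

At a leaf, the option of the reference plan is one of the available choices, so it
is enough to evaluate that option. Suppose that its job joins a test. If the state
or the hint is already $\bot$, then $\Phi$ stays equal to $B$. Otherwise $S_f$ and
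$H_f$ receive independent roundings of the same number. By (\ref{eqn: mgf}), the
expectation of each product in (\ref{eqn: potential}) does not increase, because
\[
\Bigl(\frac1{1-\omega_f}-1\Bigr)+\Bigl(\frac{1-2\omega_f}{1-\omega_f}-1\Bigr)=0
\qquad\mbox{and}\qquad\frac1{\lambda_f}-\frac1{\lambda_f}=0.
\]
If the state overflows and the hint survives, then the last summand of
(\ref{eqn: potential}) is at least
\[
B\,2^{-\Gamma+\sum_f(S_f-2H_f)/\lambda_f}\ge B.
\]
So replacing the state by $\bot$ does not increase $\Phi$. If the hint dies, $\Phi$
increases by at most $B$. This proves (\ref{eqn: induction}) for leaves.

At an internal node, $\val(W,\Lambda_W,S)$ is at most the value of the choice
$(\Lambda_{W_1},\Lambda_{W_2})$, so we evaluate this choice. The run of $W_1$
depends only on $\Lambda_{W_1}$, on $S$, and on its own coins. It is therefore
independent of the coins of the hints in $W_2$. Condition on the hints in $W_1$ and
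on this run, and apply (\ref{eqn: induction}) to $W_2$ with the states that the run
produced. This replaces the charges in $W_2$ and the potentials at its end by
$\chi(W_2)$, the potentials at the end of $W_1$, and the terms for hints dying in
$W_2$. The expected charges in $W_1$ and the expected potentials of its inherited
tests add up to the value of the entry of $W_1$. Now apply (\ref{eqn: induction})
to $W_1$. The potential of a test does not change across a child that does not list
it. For a test owned by $W$, the initial potential $\Phi(0,0)$, the term for its
hint dying, and the rest of its charge add up to $\chi_\theta$ in expectation. This
proves (\ref{eqn: induction}).

The root inherits no tests, so $\val^*\le\chi(\mbox{root})$. It remains to bound
$\chi_\theta$. Since $y_f\le\lambda_f$, inequality (\ref{eqn: mgf}) with
$\beta=1+1/\lambda_f$ and Markov's inequality give
\[
\Pr[H=\bot]\le2^{-\Gamma}\exp(\kappa)\le2^{-2g}.
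\]
By (\ref{eqn: range}), $B\le2^{g+3}\sum(d_j-e_U)$, where the sum is over the cell.
So $B2^{-\Gamma}+B\Pr[H=\bot]$ is at most $O(\eps)$ times the price of the cell.
Next, (\ref{eqn: mgf}) and $\omega_f/(1-2\omega_f)\le\omega_f+4\omega_f^2$ give
\[
\E M_3\le\exp\Bigl(\sum_f\bigl(\omega_f(y_f-\lambda_f)+4\omega_f^2y_f\bigr)\Bigr).
\]
The remaining part of $\chi_\theta$ is $\sum w(2+\E M_3)$. This is at most three
times the left side of (\ref{eqn: small terms}), and hence also at most $O(\eps)$
times the price of the cell. The lemma now follows from Theorem~\ref{thm: plan}.
\end{proof}

\begin{theorem}
For every fixed $m$ and $\eps>0$, there is a deterministic polynomial time algorithm
that computes a preemptive schedule without migration on $m$ unrelated machines,
whose total flow time is at most $1+\eps$ times the minimum over all such schedules.
\end{theorem}

\begin{proof}
Round the instance as in the appendix. For each shift, fill the table and extract a
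plan by Lemma~\ref{lem: run}, if there is one. Return the assignment of least cost,
and run SRPT on each machine. By Theorem~\ref{thm: sound} and
Lemmas~\ref{lem: run} and~\ref{lem: value}, the ratio is $1+O(\eps)$, with an
absolute constant. It remains to rescale $\eps$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Final Remarks}

We have shown that total flow time without migration has a PTAS on any fixed number
of unrelated machines. This covers identical machines, uniform machines and
restricted assignment. By \cite{GK,GKM}, the assumption that $m$ is fixed cannot be
dropped unless $\rm P=NP$.

The degree of the polynomial depends on $m$ and $\eps$, and we made no attempt to
keep it small. We do not know whether a running time of $f(m,\eps)\,n^{O(1)}$ is
possible.

The proof relies on unit weights and on the absence of migration. Both enter through
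SRPT: Lemma~\ref{lem: cover} pays the same amount for every late job and repairs
each time separately, and Lemma~\ref{lem: cells} uses the order in which jobs
complete. In particular, our method does not settle the case of identical machines
with migration and with $m$ in the input. The argument of Section~\ref{sec: dp} uses
little about scheduling, and it may be useful for other dynamic programs that add
many approximate counters along a tree.

\appendix

\section{Reduction to Small Integers}

We justify the assumptions made at the start of Section~\ref{sec: structure}. The
rounding is standard (see, e.g., \cite{BK}), except that we also make the release
times distinct.

Let $Q=\sum_j\min_ip_{ij}$. If every job runs on its fastest machine, then no flow
time exceeds $Q$. So $Q\le\OPT\le nQ$, and we may replace each $p_{ij}>nQ$ by
infinity. After this, SRPT clears any backlog within time $n^2Q$. We can therefore
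shorten every longer gap between consecutive release times to $n^2Q$, without
changing the cost of any assignment. Translate time so that the first release is at
$0$.

Let $\eta=\eps Q/n^2$. Round all release times and processing times up to multiples
of $\eta$, and then add $j\eta/n$ to the release time of job $j$, for
$j=1,\dots,n$. Measured in units of $\eta/n$, the release times are now distinct
positive integers, and the finite processing times are integers. All these numbers,
and the completion times under SRPT for any assignment, are $O(Kn^6)$.

A schedule for the rounded instance yields one for the original instance in which
each flow time is larger by at most $2\eta$. Conversely, take a schedule for the
original instance, keep its assignment, and give job $j$ the deadline
$C_j+(n+2)\eta$ in the rounded instance. Consider the jobs on one machine whose new
release times are at least $s$ and whose deadlines are at most $t$. If there are any,
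they were originally processed within $[s-2\eta,\,t-(n+2)\eta]$. Their rounded lengths
thus add up to at most $t-s$, and so all deadlines can be met. Hence rounding changes
the cost of each assignment by at most $n(n+2)\eta\le3\eps\,\OPT$.

\end{document}
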